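\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\CP}{{\mathbb{CP}}{}^{2}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Id}{\mathrm{Id}}

\title[Monopoles with two spinors and the simple type conjecture]
{Monopoles with two spinors and\\ the simple type conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract} Prompted by the use of Seiberg--Witten invariants in the study of rational blowdowns, we prove the simple type conjecture for all closed smooth $4$-manifolds with $b_1=0$ and $b_2^+>1$. We also show that a simply connected $4$-manifold with $b_2^+>1$ and nontrivial Seiberg--Witten invariant has $c_1^2\ge 0$, unless two of its basic classes differ by a class of square $-4$. In particular, $2e+3\sigma\ge 0$ if such a manifold is spin. Both results come from a quadratic relation between Seiberg--Witten invariants, which we derive from a modification of the $U(2)$ monopole equations with two spinors.
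\end{abstract}

\maketitle

\section{Introduction}

Most of what is known about smooth structures on simply connected $4$-manifolds comes from following the Seiberg--Witten basic classes through surgeries such as the rational blowdown \cite{FS2} and the knot surgery \cite{FS3}. A typical instance is the work of Akhmedov and Park \cite{AP}. They apply six lantern substitutions to a genus two Lefschetz fibration on $K3\#2\CPb$, check that the result has simple type, and deduce its minimality from the absence of basic classes $K,K'$ with $(K-K')^2=-4$. Two patterns recur in all computations of this kind with $b_2^+>1$. First, every basic class has square $c_1^2=2e+3\sigma$, which means that its moduli space has dimension zero. The assertion that this always happens is the \emph{simple type conjecture}, which goes back to Witten \cite{W}. Second, the manifolds which pass the above test for minimality have $c_1^2\ge0$. Whether minimal manifolds can lie in the region $c_1^2<0$ is one of the basic questions of geography \cite{FS4,GS}.

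In this article, we show that both patterns are forced. Theorem~\ref{theorem1} states that \emph{every closed smooth $4$-manifold with $b_1=0$ and $b_2^+>1$ has simple type}. Theorem~\ref{theorem2} states that \emph{if moreover $H_1(X;\Z)=0$, the Seiberg--Witten invariant is nontrivial, and no two basic classes satisfy $(K-K')^2=-4$, then $c_1^2\ge 0$}. For symplectic manifolds these statements are due to Taubes \cite{T1}, whose proofs use pseudoholomorphic curves. Simple type was also known in the presence of suitable embedded surfaces \cite{FS1,OS}. For arbitrary smooth manifolds, the closest results that we know are divisibility statements. Bauer and Furuta \cite{BF} found divisibility constraints on the invariants of positive dimension. Kato, Nakamura and Yasui \cite{KNY} proved the conjecture modulo $2$ under a hypothesis which for $b_1=0$ reads $b_2^+\equiv3\pmod 4$, and with Kishimoto they obtained bounds on the dimension using other primes \cite{KKNY}. A different restriction on manifolds with small $c_1^2$, in terms of the number of basic classes, is studied in \cite{FKLM}.

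The idea of the proof is as follows. Suppose that a Seiberg--Witten moduli space $\M$ has dimension $d>0$. The monopole equations for a connection on the trivial $U(2)$ bundle and \emph{two} spinors have a moduli space of dimension $4d$. Rotating one spinor gives a circle action with $\M\times\M$ in its fixed set. If the moduli space were compact and there were no other fixed points, the link of $\M\times\M$ would bound, and this forces the invariant of $\M$ to vanish. This use of a circle action follows the $PU(2)$ monopole program of Pidstrigach--Tyurin \cite{PT} and Feehan--Leness \cite{FL}, and its algebraic counterpart is localization on Quot schemes \cite{OP}. There are two obstacles. Equations with several spinors \cite{BW} have no a priori bound on the spinors \cite{HW,T2}. We observe that when the number of spinors equals the rank of the bundle, a bound is restored by adding a harmonic form whose size is proportional to the squared norm of the spinors (Lemma~\ref{bound}). The second obstacle is that further fixed points occur in the lower Uhlenbeck strata. We arrange that these have vanishing invariants, and erase them by a large perturbation after multiplying the whole problem by an integer (Lemma~\ref{erase}). No gluing theory is needed.

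Section 2 recalls the Seiberg--Witten invariants and shows how to erase a moduli space whose invariant is zero. In Section 3 we introduce the equations with two spinors and prove compactness. Section 4 constructs the perturbations, and Section 5 derives the quadratic relation. The main theorems are stated and proved in Section 6.

\section{Seiberg--Witten Invariants}

Throughout the paper, $X$ is a closed, connected, oriented, smooth $4$-manifold with $b_1=0$ and $b_2^+>1$. We assume that $b_2^+$ is odd, since otherwise all the invariants vanish. We write $c_1^2(X)=2e(X)+3\sigma(X)$. For a spin$^c$ structure $\s$ with real first Chern class $K$, the Dirac operator has complex index $(K^2-\sigma)/8$, and we put
\[
\delta(\s)=\frac{K^2-\sigma}{8}-\frac{1+b_2^+}{2}=\frac{K^2-c_1^2(X)}{8}.
\]
The twist of $\s$ by $A\in H^2(X;\Z)$ is denoted by $\s+A$.

Fix a metric. Connections and spinors are of class $L^6_1\subset C^0$, and gauge transformations are of class $L^6_2$. A norm $\|\cdot\|$ without subscript is the $L^2$ norm. Let $W^\pm$ be spinor bundles with a fixed smooth spin$^c$ connection, and let $B$ be a unitary connection on a Hermitian bundle $E$. Put $f_B=\frac{i}{2\pi}F_B$. For a section $\Phi$ of $W^+\otimes E$, we write the Weitzenb\"ock formula as
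\begin{equation}\label{weitz}
\langle D_B^*D_B\Phi,\Phi\rangle=\langle\nabla_B^*\nabla_B\Phi,\Phi\rangle+\langle f_B^+,\mu(\Phi)\rangle+O(|\Phi|^2),
\end{equation}
where the last term does not involve $B$. Here $\mu(\Phi)\in\Lambda^+\otimes\mathrm{Herm}(E)$. If we identify $\Lambda^+$ with the traceless Hermitian endomorphisms of $W^+$, then $\mu(\Phi)$ is a fixed nonzero multiple of the part of $\Phi\otimes\Phi^*$ which is traceless on $W^+$.

Suppose that $\s$ has spinor bundles $W^\pm\otimes M$, for a line bundle $M$. The Seiberg--Witten equations for a connection $b$ on $M$ and a spinor $\varphi$ are
\begin{equation}\label{sw}
F(b,\varphi):=\big(f_b^+-\mu(\varphi)-\eta,\ D_b\varphi\big)=0,
\end{equation}
where $\eta$ is a smooth self-dual form. Solutions with $\varphi=0$ exist only if the harmonic part of $\eta$ is the self-dual harmonic part of $c_1(M)$. Since $b_1=0$, we can put $b$ in Coulomb gauge $b=b_0+a$, $d^*a=0$, where $b_0$ is a fixed connection with harmonic curvature, and the remaining gauge group is $S^1$. For generic $\eta$ the moduli space $\M(\s)$ is a closed manifold of dimension $2\delta(\s)$, oriented by a choice of homology orientation. The free $S^1$ action defines a class $U\in H^2(\M(\s))$.

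\begin{defn}
The \emph{Seiberg--Witten invariant} is $SW(\s)=\langle U^{\delta(\s)},[\M(\s)]\rangle$, and it is zero if $\delta(\s)<0$. If $SW(\s)\ne0$, then $\s$ and its first Chern class are called \emph{basic}. The manifold $X$ has \emph{simple type} if $\delta(\s)=0$ for all basic $\s$.
\end{defn}

There are finitely many basic spin$^c$ structures, and the set of basic classes is symmetric about the origin \cite{W,GS}.

A moduli space with $SW(\s)=0$ cannot always be perturbed away, because its Bauer--Furuta invariant may be a nonzero torsion class. The next two lemmas get around this.

\begin{lem}\label{torsion} Let $\xi$ be an oriented real vector bundle of rank $r$ over a compact manifold $Z$ with $\dim Z\le 2r-3$. Let $f$ be a section which has no zeros on $\partial Z$ and has vanishing relative Euler class. Then there is $k_0\geq 1$ such that, for every positive multiple $k$ of $k_0$, the section $(f,z^k-1)$ of $\xi\oplus\C$ over $Z\times\{|z|\le2\}$ is homotopic rel boundary to a nowhere zero section.
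\end{lem}

\begin{proof} In this range of dimensions the complete obstruction is the relative Euler class $\gamma(f)$ in the stable cohomotopy of $(Z,\partial Z)$ twisted by $\xi$; see \cite[Part II, \S4]{CJ}. By Serre's finiteness theorem, the Hurewicz map from this group to $H^r(Z,\partial Z)$ is a rational isomorphism. Thus $\gamma(f)$ has finite order $k_0$. Euler classes are multiplicative and $z^k-1$ has degree $k$, so the obstruction for $(f,z^k-1)$ is the double suspension of $k\gamma(f)=0$.
\end{proof}

\begin{lem}\label{erase} Suppose that $SW(\s)=0$ and that \eqref{sw} has no solutions with $\varphi=0$. Then there is $k_0\ge1$ such that, for every positive multiple $k$ of $k_0$, there is a gauge equivariant map $g(b,\varphi,z)$ for which the equation
\[
\big(F(b,\varphi),\ z^k-1\big)=g(b,\varphi,z),\qquad z\in\C,
\]
has no solutions. In Coulomb gauge, $g$ is a bounded continuous map from $C^0$ to $C^0$, and it vanishes when $\|\varphi\|_\infty$ is small.
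\end{lem}

\begin{proof} In Coulomb gauge write $F=l+c$, where $l(a,\varphi)=(\frac{i}{2\pi}d^+a,D_{b_0}\varphi)$. The operator $l:L^6_1\to L^6$ is Fredholm, and $c:C^0\to C^0$ is continuous and bounded on bounded sets. For large $R$, the compact zero set of $F$ lies in
\[
N_R=\{\|a\|_\infty<R,\ \ R^{-1}<\|\varphi\|_\infty<R\}.
\]
Let $\beta$ be an invariant continuous cutoff function, equal to $1$ on $N_R$ and to $0$ outside $N_{2R}$. Using partitions of unity, choose a bounded sequence of finite rank operators $P$ on the $C^0$ target space which converges strongly to the identity. We take them to have smooth values, to preserve the two summands, and to be complex linear on spinors. The zeros of
\[
F_P=l+c+\beta\,(Pc-c)
\]
lie in $N_{2R}$, so they are bounded in $L^6_1$ uniformly in $P$. Along the sequence they subconverge in $C^0$ to zeros of $F$. We can therefore fix $P$ so that all zeros of $F_P$ lie in $N_R$.

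Let $V$ be a large finite dimensional space of smooth sections, the sum of a real space of forms and a complex space of spinors, which contains the image of $P$ and maps onto the cokernel of $l$. Put $V'=l^{-1}(V)$. Then $F_P$ maps $V'\cap N_R$ to $V$. It defines a section, with compact zero set, of an oriented bundle of rank $\dim V$ over $(V'\cap N_R)/S^1$. This manifold has dimension $\dim V+2\delta(\s)$, and it is the product of an open cell and a complex projective space. As usual for finite dimensional approximations \cite{BF}, the relative Euler class is dual to $SW(\s)$ times a generator of $H_{2\delta(\s)}$. So it vanishes.

Lemma~\ref{torsion} now gives a compactly supported equivariant map $h:(V'\cap N_R)\times\C\to V\oplus\C$ such that $(F_P,z^k-1)+h$ has no zeros on its domain. By Tietze's theorem and averaging, extend $h$ to a bounded, equivariant, $C^0$-continuous map with values in $V\oplus\C$ which vanishes outside $N_R\times\C$. Then $(F_P,z^k-1)+h$ has no zeros outside $N_R\times\C$. A zero inside would have $l(a,\varphi)\in V$ and so would lie in $V'\times\C$, where there are none. We take $g=(F-F_P,0)-h$.
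\end{proof}

\section{Monopoles with Two Spinors}

In Sections 3--5 we fix spin$^c$ structures $\s_1,\s_2$ with first Chern classes $K_1,K_2$, and a class $D\in H^2(X;\Z)$. We put
\begin{equation}\label{qn}
q=\delta(\s_1)+\delta(\s_2),\qquad n=q-\tfrac12(K_1-K_2)\cdot D,
\end{equation}
and assume that $\delta(\s_1)\ge 0$, $\delta(\s_2)\ge0$ and $n\ge1$.

\subsection{The Equations} Let $L$ be a line bundle with $c_1(L)=D$. Let $W_1^\pm$ and $W_2^\pm$ be the spinor bundles of $\s_1-D$ and $\s_2$. For $\ell\ge0$, let $E_\ell$ be the rank two Hermitian bundle with determinant $L$ and $c_2=-\ell$.

A \emph{configuration of level $\ell$} is a quadruple $x=(B,\Phi_1,\Phi_2,z)$. Here $B$ is a unitary connection on $E_\ell$ whose determinant is in Coulomb gauge, $\Phi_j$ is a section of $W_j^+\otimes E_\ell$, and $z\in\C$. We write $\Phi=(\Phi_1,\Phi_2)$ and $\mu(\Phi)=\mu(\Phi_1)+\mu(\Phi_2)$. Let $\mathcal G$ be the group of unitary automorphisms with constant determinant. The group $G=\mathcal G\times S^1$ acts by
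\[
(u,\lambda)\cdot x=(u(B),\ \lambda^{-1}u\Phi_1,\ u\Phi_2,\ z).
\]
We let $(u,\lambda)$ act on $\C^q$ by the scalar $\lambda^{-1}\det u$, and on $\C^{n-1}$ by $\lambda^{-1}$.

Fix a nonzero self-dual harmonic form $\theta$. Given a self-dual form $\eta_0$ with $|\eta_0|\le1$, a smooth positive function $t$ on $[0,\infty)$, and an integer $k\ge1$, we consider the equations
\begin{equation}\label{main}
\begin{aligned}
f_B^+-\mu(\Phi)-\big(\eta_0+t(\|\Phi\|^2)\,\theta\big)\otimes\Id&=\p_0(x),\\
D_B\Phi_j&=\p_j(x)\qquad (j=1,2),\\
z^k-1&=\p_3(x),\\
0&=\p_4(x)\in\C^q,\\
0&=\p_5(x)\in\C^{n-1}.
\end{aligned}
\end{equation}
The last two equations serve to cut down the dimension. We write $\|\p(x)\|_\infty$ for the largest of the sup norms of the six components of the perturbation.

A sequence $x_i$ \emph{converges weakly} to a configuration $x$, possibly of another level, if the following hold. The spinors of $x_i$ are uniformly bounded and $z_i\to z$. Off a finite set $S\subset X$, there are bundle identifications of determinant one under which the connections and spinors converge weakly in $L^6_{1,\mathrm{loc}}$.

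\begin{defn}\label{adm} A perturbation $\p$, defined on the configurations of all levels, is \emph{admissible} if:
\begin{enumerate}
\item it is $G$-equivariant, and it is a smooth bounded map into $C^0$ with compact derivative at each point;
\item if $x_i$ converges weakly to $x$, then $\p(x_i)\to\p(x)$ uniformly on compact subsets of $X\setminus S$;
\item if both spinors take values in a parallel line subbundle $M$, then $\p_0(x)$ vanishes on $M^\perp$.
\end{enumerate}
\end{defn}

We call $x$ \emph{split} if there is a parallel orthogonal decomposition $E_\ell=M_1\oplus M_2$ into line bundles with $\Phi_j$ taking values in $M_j$. Such a configuration is fixed by the circle $\{(\mathrm{diag}(\lambda,1),\lambda)\}\subset G$. It has \emph{class} $A\in H^2(X;\Z)$ if $c_1(M_1)=D+A$ and $c_1(M_2)=-A$. Its level is then
\begin{equation}\label{level}
\ell=A^2+A\cdot D.
\end{equation}
When $\p=0$ and $t$ is constant, the first two lines of \eqref{main} for split configurations of class $A$ are the Seiberg--Witten equations for $\s_1+A$ and for $\s_2-A$.

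\subsection{A Priori Bounds} The equation $\mu(\Phi_1)+\mu(\Phi_2)=0$ has nonzero solutions at a point, which is why the usual bound on the spinors fails. The equation $\mu(\Phi)=\nu\otimes\Id$ with $\nu\ne0$ behaves much better.

\begin{lem}\label{alg} There is a constant $c_0>0$ with the following property. If $\mu(\Phi)=\nu\otimes\Id$ at a point of $X$, with $\nu\in\Lambda^+$ nonzero, then $\Phi_1$ and $\Phi_2$ are both nonzero there and $|\Phi|^2=c_0|\nu|$. Moreover, for a single spinor, $\mu(\Phi_j)=0$ implies $\Phi_j=0$.
\end{lem}

\begin{proof} Identify $W_1^+$ and $W_2^+$ at the point, compatibly with the action of $\Lambda^+$. In an orthonormal basis which diagonalizes $\nu$, write $\Phi_j=(\alpha_j,\beta_j)$. Let $\alpha$ and $\beta$ be the $2\times2$ matrices with columns $\alpha_j$ and $\beta_j$. After ordering the basis suitably, the equation becomes
\[
\alpha\beta^*=0,\qquad \alpha\alpha^*-\beta\beta^*=a\,\Id,
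\]
where $a>0$ is a fixed multiple of $|\nu|$. The second equation shows that $\alpha$ is invertible, and then the first gives $\beta=0$. Hence $|\Phi|^2=2a$. For a single spinor with $\mu(\Phi_j)=0$, the equation $\alpha_j\beta_j^*=0$ forces one of $\alpha_j,\beta_j$ to vanish, and $\alpha_j\alpha_j^*=\beta_j\beta_j^*$ forces the other to vanish.
\end{proof}

The following lemma is the key to the paper.

\begin{lem}\label{bound} There are $\varepsilon,\tau>0$, independent of $\eta_0$ and $k$, with the following properties. Suppose that $\tau\le t(\rho)\le\tau+\varepsilon\rho$ for all $\rho$, and let $x$ be a solution of \eqref{main}, of any level, with $\|\p(x)\|_\infty\le R$.
\begin{enumerate}
\item[(a)] If $R\le1$, then neither $\Phi_1$ nor $\Phi_2$ vanishes identically.
\item[(b)] If $x$ is split, then $\|\Phi\|^2\le\rho_0(R)$, where $\rho_0(R)$ does not depend on the function $t$.
\item[(c)] If $t(\rho)=\tau+\varepsilon\rho$ for all large $\rho$, then $\|\Phi\|$ is bounded by a constant depending on $R$ and $t$.
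\end{enumerate}
\end{lem}

\begin{proof} Put $\rho=\|\Phi\|^2$, $t=t(\rho)$ and $m=\mu(\Phi)+t\theta\otimes\Id$. The first equation says that $f_B^+-m$ is bounded. Since $\theta$ is closed and self-dual, the $L^2$ product of $f_B^+$ with $\theta\otimes\Id$ is the constant $D\cdot[\theta]$. Therefore
\[
\int_X\langle f_B^+,\mu(\Phi)\rangle=\int_X\langle f_B^+,m\rangle-t\,D\cdot[\theta]\ \ge\ \tfrac12\|m\|^2-C(1+t).
\]
Integrating \eqref{weitz} and summing over the two spinors, we obtain
\begin{equation}\label{est}
\|\nabla_B\Phi\|^2+\tfrac12\|m\|^2\le C(1+\rho+t),
\end{equation}
where $C$ depends only on $R$ and the fixed data.

(a) If one spinor is zero, then Lemma~\ref{alg} and homogeneity give the pointwise inequality $|m|\ge c(|\Phi|^2+t|\theta|)$. Thus $\rho^2+t^2\le C'(1+\rho+t)$, which bounds $t$. We choose $\tau$ larger than the bound for $R=1$.

(b) If $x$ is split, then $\mu(\Phi_1)$ and $\mu(\Phi_2)$ are orthogonal, so $\|\mu(\Phi)\|\ge c\rho$. For small $\varepsilon$ this gives $\|m\|\ge\frac12c\rho-C\tau$, and \eqref{est} bounds $\rho$.

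(c) Decrease $\varepsilon$ so that $c_0\varepsilon\int_X|\theta|<1$. Suppose that $\rho\to\infty$ along a sequence of solutions, and put $\Psi=\Phi/\sqrt\rho$. By \eqref{est}, $\|\nabla_B\Psi\|$ is bounded, so $\Psi$ is bounded in $L^4$ by the Kato and Sobolev inequalities. Since $t/\rho\to\varepsilon$, \eqref{est} also gives
\[
\|\mu(\Psi)+\varepsilon\theta\otimes\Id\|\longrightarrow0.
\]
Fix $a>0$. By Lemma~\ref{alg} and compactness, at points where $|\theta|\ge a$ and $|\Psi|\le1/a$, the number $|\Psi|^2-c_0\varepsilon|\theta|$ is uniformly small when $|\mu(\Psi)+\varepsilon\theta\otimes\Id|$ is small. The remaining points form a set whose measure tends to zero with $a$, uniformly along the sequence, because $\|\Psi\|=1$ and the zero set of $\theta$ has measure zero \cite{Bar}. Hence $|\Psi|^2\to c_0\varepsilon|\theta|$ in measure. By the $L^4$ bound, the convergence holds in $L^1$. This gives $1=c_0\varepsilon\int_X|\theta|$, a contradiction.
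\end{proof}

\subsection{Compactness} We use Uhlenbeck's theorem \cite{U1,U2} in the form which is standard for perturbed instanton equations; see \cite[\S4.4]{DK} and \cite{Kr}.

\begin{thm}\label{uhl} Let $B_i$ be connections on $E_\ell$ with determinants in Coulomb gauge and with $f_{B_i}^+$ uniformly bounded. Then, under identifications of determinant one off a finite set $S$, a subsequence converges weakly in $L^6_{1,\mathrm{loc}}$ to an $L^6_1$ connection on some $E_{\ell'}$ with $\ell'\ge\ell$. If $\ell'=\ell$, one can take $S=\emptyset$.
\end{thm}

\begin{lem}\label{compact} Let $\p^{(i)}$ be admissible perturbations which converge uniformly to an admissible $\p$. Let $x_i$ be solutions of the corresponding equations \eqref{main}, with $\|\Phi\|$ bounded. Then $\|\Phi\|_\infty$, $\|f_B^+\|_\infty$, $\|f_B\|$ and the levels are bounded, in terms of the bounds on $\|\Phi\|$ and on the perturbations. A subsequence has constant level $\ell$ and converges weakly to a solution for $\p$ of level $\ell'\ge\ell$. If $\ell'=\ell$, it converges in $L^6_1$ modulo gauge.
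\end{lem}

\begin{proof} By the first equation, $\langle f_B^+,\mu(\Phi)\rangle\ge|\mu(\Phi)|^2-C|\Phi|^2\ge-C|\Phi|^2$ pointwise. Test the equations $D_B^*D_B\Phi_j=D_B^*\p_j^{(i)}$ against $(1+|\Phi|^2)^a\Phi_j$, for $a\geq 0$, and sum over $j$. Since $\p_j^{(i)}$ is bounded, Kato's inequality and Moser iteration bound $\|\Phi\|_\infty$ independently of $B$. Hence $f_B^+$ is bounded. The Chern--Weil formula
\[
\|f_B^-\|^2-\|f_B^+\|^2=-2\ell-D^2
\]
then bounds $\ell$ and $\|f_B\|$.

Apply Theorem~\ref{uhl}. By elliptic estimates the spinors subconverge weakly in $L^6_{1,\mathrm{loc}}(X\setminus S)$. Each limit $\Phi_j$ is bounded, lies in $L^2_1$, and has $D_B\Phi_j$ bounded, so it is of class $L^6_1$ on $X$. By Definition~\ref{adm}(2) the limit solves the equations. If $S=\emptyset$, all terms of order zero converge uniformly, and the elliptic estimate in Coulomb gauge relative to the limit gives convergence in $L^6_1$.
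\end{proof}

\section{Admissible Perturbations}

We construct perturbations from the resolvent $R_B=(1+\nabla_B^*\nabla_B)^{-1}$ on sections of $E_\ell$. As an operator $L^6\to L^6_2$ it is an isomorphism which depends smoothly on $B$. It preserves parallel subbundles, and it satisfies $\|R_Bv\|_\infty\le\|v\|_\infty$ and $\|\nabla_BR_Bv\|\le\|v\|$.

\begin{defn} A \emph{natural section of type $j$} is a finite linear combination of maps
\[
x\longmapsto R_B\,h_1R_B\,h_2\cdots R_B\,h_rR_B\langle\Phi_j,\psi\rangle,
\]
where $r\ge 0$, the $h_i$ are smooth complex functions on $X$, and $\psi$ is a smooth section of $W_j^+$.
\end{defn}

A natural section $v$ of type $j$ takes values in the sections of $E_\ell$ and transforms under $G$ as $\Phi_j$ does. It is a smooth map into $L^6_2$, so it has compact derivative as a map into $C^0$.

It is also continuous under weak convergence. Indeed, suppose that $x_i$ converges weakly to $x$, and that uniformly bounded sections $v_i$ converge to $v$ locally uniformly off $S$. Then $R_{B_i}v_i$ is bounded in $L^\infty$ and in $L^6_{2,\mathrm{loc}}(X\setminus S)$, and its covariant derivative is bounded in $L^2$. Any limit $v'$ lies in $L^2_1$ and solves $(1+\nabla_B^*\nabla_B)v'=v$ off $S$. Points have zero capacity, so $v'=R_Bv$.

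Let $E^j(x)$ be the smallest parallel subbundle in which $\Phi_j$ takes values.

\begin{lem}\label{span} The values at $x$ of the natural sections of type $j$ are dense in the continuous sections of $E^j(x)$. The numbers $\langle hv(x),v'(x)\rangle_{L^2}$, for smooth functions $h$ and natural sections $v,v'$ of type $j$, determine the triple $(E^j(x),B|_{E^j(x)},\Phi_j)$ up to isomorphism.
\end{lem}

\begin{proof} Consider a bounded operator $T$ between the $L^2$ sections of two bundles with connections, which commutes with multiplication by functions and intertwines the resolvents. We claim that $T$ is a parallel bundle map. The first property makes it a bounded measurable bundle map. By the second, it preserves $L^2_2$ and intertwines the Laplacians. So it intertwines the commutators $[\nabla^*\nabla,h]=\Delta h-2\nabla_{\mathrm{grad}\,h}$, and hence the covariant derivatives. This proves the claim.

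Let $H$ be the closed span in $L^2$ of the sections $hv(x)$, with $v$ of type $j$. It is invariant under $R_B$ and under multiplication by functions. Applying the claim to the orthogonal projection onto $H$, we see that $H$ consists of the $L^2$ sections of a parallel subbundle of $E^j(x)$. Since $R_B$ is injective, $\Phi_j$ takes values in this subbundle, which is therefore $E^j(x)$. The operator $R_B^2:L^2\to C^0$ is bounded with dense image, and $R_B^2hv$ is natural. This gives the first statement.

If two configurations give the same numbers, there is a unitary operator between the two spaces $H$ which matches the sections $hv$. By the claim it is a parallel isomorphism. It matches the sections $R_B\langle\Phi_j,\psi\rangle$, and hence the spinors.
\end{proof}

A \emph{natural function} is a bounded smooth real function of $z$, of $\|\Phi_1\|^2$ and $\|\Phi_2\|^2$, and of finitely many of the numbers in Lemma~\ref{span}. Natural functions are $G$-invariant.

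If $v_1,v_2$ have types $1,2$, then $w=\langle hv_1,v_2\rangle_{L^2}$ transforms by $\lambda^{-1}$. So $w$ times a section of type $2$ transforms like $\Phi_1$, and $\bar w$ times a section of type $1$ transforms like $\Phi_2$. By a section of \emph{weight $j$} we mean a finite sum of natural sections of type $j$ and of such products which transform like $\Phi_j$. Consider the following terms:
\begin{itemize}
\item for $\p_0$, the terms $\nu\otimes vv^*$, with $\nu$ a smooth self-dual form and $v$ of weight $1$ or $2$;
\item for $\p_j$ with $j=1,2$, the terms $\psi\otimes v$, with $\psi$ a smooth section of $W_j^-$ and $v$ of weight $j$;
\item for $\p_3$, constants;
\item for $\p_4$, constant vectors times $\langle v_1\wedge v_2,\zeta\rangle_{L^2}$, with $v_j$ of weight $j$ and $\zeta$ a smooth section of $L$;
\item for $\p_5$, constant vectors times a function $w$ as above.
\end{itemize}
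A finite sum of these terms, with natural functions as coefficients, satisfies all the conditions of Definition~\ref{adm} except boundedness. We make it admissible by \emph{truncation}: we compose each component pointwise with a bounded smooth radial map which is the identity on a ball of our choice.

\begin{lem}\label{free} Suppose that $\Phi_1\neq0$, $\Phi_2\ne0$, $E^1(x)+E^2(x)=E_\ell$, and $x$ is not split. Then $x$ has trivial stabilizer in $G$, and the values at $x$ of admissible perturbations are dense in the target of \eqref{main}.
\end{lem}

\begin{proof} Since $x$ is not split, $E^1(x)$ and $E^2(x)$ are not orthogonal. If $(u,\lambda)$ fixes $x$, then $u$ is parallel, and it acts by $\lambda$ on $E^1(x)$ and by $1$ on $E^2(x)$. Hence $\lambda=1$ and $u=1$. By Lemma~\ref{span}, some function $w$ is nonzero at $x$. So for each $j$, the values at $x$ of the sections of weight $j$ are dense in $C^0(E_\ell)$, and the terms listed above span a dense subspace.
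\end{proof}

We call a configuration \emph{free} if it satisfies the hypotheses of Lemma~\ref{free}.

\section{A Quadratic Relation}

Let $T$ be the torsion subgroup of $H^2(X;\Z)$. Recall that the number $n$ in \eqref{qn} is assumed to be positive.

\begin{prop}\label{relation} Suppose that $X$ admits an almost complex structure, and that
\begin{equation}\label{hyp}
SW(\s_1+A)\,SW(\s_2-A)=0\quad\text{for all } A\notin T \text{ with } A^2+A\cdot D\ge0.
\end{equation}
Then
\[
\sum_{A\in T}SW(\s_1+A)\,SW(\s_2-A)=0.
\]
\end{prop}

\begin{proof} Take a metric which is Hermitian for an almost complex structure $J$, and let $\varepsilon,\tau$ be as in Lemma~\ref{bound}. Since $b_2^+>1$, a generic small $\eta_0$ has the following two properties:
\begin{enumerate}
\item[(i)] for no real $t$ is the harmonic part of $\eta_0+t\theta$ the self-dual harmonic part of an integral class;
\item[(ii)] for $\eta=\eta_0+\tau\theta$ and all $A\in T$, the spaces $\M(\s_1+A)$ and $\M(\s_2-A)$ are cut out transversely.
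\end{enumerate}

\medskip\noindent\emph{Step 1: erasing the split solutions of class $A\notin T$.}
Let $\mathcal A$ be the set of classes $A\notin T$ with $A^2+A\cdot D\ge0$ such that the equations \eqref{sw} for $\s_1+A$ and for $\s_2-A$ both have solutions. It is finite, by Lemma~\ref{bound}(b) and the curvature bound in Lemma~\ref{compact}.

Let $A\in\mathcal A$. By \eqref{hyp}, one of the two invariants vanishes, say the first. Apply Lemma~\ref{erase} to $\s_1+A$, with one integer $k$ for all of $\mathcal A$. Multiply the resulting map by a cutoff function of $\|\Phi_2\|$, which is $0$ near $\Phi_2=0$ and is $1$ on the solutions for $\s_2-A$. We leave the equations on $M_2$ unperturbed. This defines a perturbation $g$ of the equations for split configurations of class $A$. For $A\notin\mathcal A$, put $g=0$. Then $g$ is continuous and equivariant, and it vanishes near the configurations with a zero spinor. With $t=\tau$ and perturbation $g$, there are no split solutions of class $A\notin T$ on any level $\ell\geq 0$.

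Choose $R$ with $\|g\|_\infty\le R-3$. Fix a function $t$ with $\tau\le t(\rho)\le\tau+\varepsilon\rho$, equal to $\tau$ for $\rho\le\rho_0(R)+1$ and to $\tau+\varepsilon\rho$ for large $\rho$. By Lemmas~\ref{bound}(b) and~\ref{compact}, the split solutions for all perturbations of norm at most $R$ have $t=\tau$ and belong to finitely many classes. They are bounded in $L^6_1$ once both line bundles are put in Coulomb gauge. Let $\K$ be the union, over these classes, of closed $L^6_1$ balls of split configurations in Coulomb gauge which contain these solutions in their interiors. With the $C^0$ topology, $\K$ is compact, and admissible perturbations and natural functions are continuous on it.

We now approximate $g$ on $\K$ by an admissible perturbation. Let $\K_0$ be the support of $g$ in $\K$, and let $0<\gamma<1$. At a point $x\in\K_0$ both spinors are nonzero, so $E^j(x)=M_j$. By Lemma~\ref{span}, there is an admissible $\p^x$ with $\|\p^x-g\|_\infty<\gamma$ at $x$. The same inequality holds on an invariant neighborhood $O_x\subset\K$, which we take to consist of configurations of the same class as $x$. By the second part of Lemma~\ref{span}, natural functions separate $x$ from every other orbit in $\K$. By compactness, there is a natural function $\beta_x\ge0$ which is positive at $x$, vanishes on $\K\setminus O_x$, and vanishes on all configurations with a zero spinor.

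Choose finitely many $\beta_x$ whose sum is positive on $\K_0$. Multiplying them by a smooth function of their sum, we arrange that $\sum\beta_x\le1$ everywhere, with equality on $\K_0$. Then $\sum\beta_x\p^x$ is within $\gamma$ of $g$ on all of $\K$. Truncate it to an admissible perturbation $\p$ of norm at most $R-1$, without changing it on $\K$. We can take $\p_4=\p_5=0$.

For small $\gamma$, the equations with perturbation $\p$ have no split solutions of class $A\notin T$. Otherwise, as $\gamma\to0$, such solutions would subconverge in $\K$ to a solution for $g$. On the part of $\K$ with $A\in T$ we have $\p=0$. So the split solutions modulo $G$ form the regular space
\[
\mathcal F=\coprod_{A\in T}\M(\s_1+A)\times\M(\s_2-A)\times\{z^k=1\},
\]
which lies on level $0$ by \eqref{level}.

All further changes of $\p$ will have total norm less than $1$. Then \emph{every solution is split or free}. Indeed, the present $\p$ vanishes when a spinor is zero, so Lemma~\ref{bound}(a) shows that both spinors of a solution are nonzero. If they took values in one parallel line bundle $M$, then by Definition~\ref{adm}(3) the connection on $M^\perp$ would have $f^+=\eta_0+t\theta$, contrary to (i). By Lemma~\ref{bound}(c), Lemma~\ref{compact} applies to every sequence of solutions.

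\medskip\noindent\emph{Step 2: cutting down the fixed set.}
On $\mathcal F$, the functions $\langle v_1\wedge v_2,\zeta\rangle_{L^2}$ are sections of a line bundle with first Chern class $\pm(U_1+U_2)$, where $U_j$ is the class $U$ of the $j$th factor. By Lemma~\ref{span} they have no common zero. Since $\dim\mathcal F=2q$, a small generic choice of $\p_4$ cuts $\mathcal F$ down to finitely many points, each nondegenerate among split solutions. Their signed number is, up to an overall sign,
\begin{equation}\label{count}
k\binom{q}{\delta(\s_1)}\sum_{A\in T}SW(\s_1+A)\,SW(\s_2-A).
\end{equation}
Note that any $\p_5$ vanishes on split configurations, by equivariance. From now on we only add small perturbations taken from finite dimensional spaces. By the implicit function theorem and the compactness of $\K$, these points persist with their signs, and no other split solutions appear.

\medskip\noindent\emph{Step 3: the index.}
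At a split solution $\mathcal G$ acts freely. The linearization of \eqref{main}, together with gauge fixing for $\mathcal G$, decomposes under the stabilizer circle. The part of weight zero is invertible by Step 2. The rest has weights $\pm1$. Up to compact terms it is the sum of the following four operators, listed with their complex indices:
\[
\begin{array}{ll}
d^*\oplus d^+\text{ coupled to }M_1\otimes M_2^{-1}, & -(1+b_2^+)-D^2,\\[2pt]
\text{the Dirac operator on }W_1^+\otimes M_2, & \big((K_1-2D)^2-\sigma\big)/8,\\[2pt]
\text{the Dirac operator on }W_2^+\otimes M_1,\quad & \big((K_2+2D)^2-\sigma\big)/8,\\[2pt]
\text{the zero map to }\C^{n-1}, & -(n-1).
\end{array}
\]
By \eqref{qn}, the first three indices add up to $n$. So the real index on level $0$ is $2$. Raising the level by one lowers the real index of $d^*\oplus d^+$ by $8$, and raises that of each of the two Dirac operators by $2$. After dividing by the remaining circle, the space of free solutions of level $\ell$ modulo $G$ has expected dimension $1-4\ell$.

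\medskip\noindent\emph{Step 4: emptying the positive levels.}
Only finitely many levels carry solutions. Let $\ell$ be the largest, and suppose that $\ell>0$. By Lemma~\ref{compact}, the solutions of level $\ell$ form a compact set modulo $G$, and they are all free. By Lemma~\ref{free}, some finite dimensional space of admissible perturbations maps onto the cokernel of the linearization at each of them. By Sard's theorem, adding a small generic element of this space makes level $\ell$ regular. It is then empty, since $1-4\ell<0$. The higher levels remain empty by Lemma~\ref{compact}. Repeating this, we empty all positive levels. The space of solutions of level $0$ modulo $G$ is then compact, and this remains true after small perturbations.

\medskip\noindent\emph{Step 5: counting boundary points.}
At a split solution, the kernel and the cokernel of the linearization have only the weights $\pm1$. Give them the complex structures for which the circle acts by scalar multiplication. By Step 3 they are $\C^{m+1}$ and $\C^m$ for some $m\ge0$. In an equivariant Kuranishi chart, the nearby solutions modulo $G$ are the orbits of zeros of an equivariant map
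\[
\kappa:\C^{m+1}\longrightarrow\C^m
\]
defined near the origin. These charts vary smoothly with a small perturbation, and the split solution stays at the origin.

The solutions which lie outside small open balls about the origins of these charts form a compact set of free orbits. As in Step 4, one more small perturbation makes them regular. Increase the radii slightly, so that the boundary spheres are transverse to the solutions. The solutions outside the open balls, modulo $G$, now form a compact $1$-manifold $\mathcal N$. Its boundary points in one chart are the zeros of the section of $\mathcal O(1)^{\oplus m}$ over $\mathbb{CP}^m$ defined by $\kappa$. For the complex orientations just chosen, their signed number is $1$.

It remains to orient $\mathcal N$, which we do as in \cite{D}. The structure $J$ identifies $\Lambda^1$ with $\Lambda^{0,1}$, and $\Lambda^0\oplus\Lambda^+$ with $\Lambda^{0,0}\oplus\Lambda^{0,2}$. In this way $d_B^*\oplus d_B^+$ on $\mathfrak u(E_0)$ has the same symbol as $\bar\partial_B^*\oplus\bar\partial_B$ on $\mathrm{End}(E_0)$. So at every configuration a linear homotopy of Fredholm operators joins our linearized operator to a complex linear one, equivariantly for $G$. This orients the determinant line, and hence $\mathcal N$.

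At a split solution the homotopy respects the weights. On the part of weight zero, it gives the product orientation of $\M(\s_1+A)\times\M(\s_2-A)$, for the homology orientation defined by $J$. On the rest, it differs from the orientation used in the Kuranishi chart by $(-1)^{n_-}$, where $n_-$ is the complex index of the part of weight $-1$. By the index theorem, $n_-$ depends only on real Chern classes, so it is the same for all $A\in T$. Thus, up to one overall sign, the signed number of boundary points of $\mathcal N$ is \eqref{count}. This number is zero, and the proposition follows.
\end{proof}

\begin{exmp}\label{Ex} The hypothesis \eqref{hyp} cannot be dropped. Let $X=K3\#\CPb$, with basic classes $\pm E$, and take $K_1=E$, $K_2=-E$, $D=E$. Then $n=1$ and $SW(\s_1)SW(\s_2)\ne0$. The class $A=-E$ exchanges $K_1$ and $K_2$, and it has $A^2+A\cdot D=0$. So there is a second split solution on level $0$, and the two cancel.
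\end{exmp}

\section{Simple type and the sign of $c_1^2$}

In this section we apply Proposition~\ref{relation} twice, first to a vertex and then to an edge of a convex hull of basic classes.

\begin{thm}\label{theorem1} Every closed, connected, oriented, smooth $4$-manifold $X$ with $b_1(X)=0$ and $b_2^+(X)>1$ has Seiberg--Witten simple type.
\end{thm}

\begin{proof} Suppose that some basic class $K$ has $\delta>0$. By the blowup formula \cite{FS1}, the class $K+E_1+\cdots+E_\delta$ is basic on $X\#\delta\CPb$, and it has the same $\delta$. The characteristic class $K+3E_1+\cdots+3E_\delta$ has square $2e+3\sigma$ on this manifold, which is therefore almost complex by Wu's theorem \cite[\S1.4]{GS}. So we may assume that $X$ is almost complex.

Now let $\delta>0$ be the largest value of $\delta(\s)$ over all basic $\s$. Among the basic spin$^c$ structures with this value, choose $\s$ so that its real first Chern class $K$ is a vertex of the convex hull of their real first Chern classes. For $c\in T$, take
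\[
\s_1=\s,\qquad \s_2=\s+c,\qquad D=0.
\]
Then $n=q=2\delta>0$. To check \eqref{hyp}, suppose that $A^2\ge0$ and that $\s_1+A$ and $\s_2-A$ are both basic. Their first Chern classes are $K\pm2A$, so
\[
\delta(\s_1+A)+\delta(\s_2-A)=2\delta+A^2\ge2\delta.
\]
By maximality, both terms on the left are equal to $\delta$. Since $K$ is a vertex and is the midpoint of $K+2A$ and $K-2A$, the class $A$ is torsion. Thus \eqref{hyp} holds, and Proposition~\ref{relation} gives
\[
\sum_{A\in T}SW(\s+A)\,SW(\s+c-A)=0\qquad\text{for all }c\in T.
\]
This says that the element $\sum_{A\in T}SW(\s+A)[A]$ of the group ring $\mathbb Q[T]$ has square zero. This ring is a product of fields, so the element is zero. In particular $SW(\s)=0$, a contradiction.
\end{proof}

\begin{thm}\label{theorem2} Let $X$ be a closed, connected, oriented, smooth $4$-manifold with $H_1(X;\Z)=0$, $b_2^+(X)>1$, and nontrivial Seiberg--Witten invariant. If $X$ has no two basic classes $K,K'$ with $(K-K')^2=-4$, then $c_1^2(X)\ge0$.
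\end{thm}

\begin{proof} Here $T=0$, and we identify spin$^c$ structures with their first Chern classes. By Theorem~\ref{theorem1}, every basic class has square $c_1^2(X)$. In particular $X$ is almost complex. Let $\Pi$ be the convex hull of the basic classes, and suppose that $c_1^2(X)<0$.

Let $K$ be a vertex of $\Pi$, and let $K^{(1)},\dots,K^{(s)}$ be the adjacent vertices. Since $-K\in\Pi$, we can write $-2K=\sum a_i(K^{(i)}-K)$ with $a_i\ge0$. Since $K^{(i)}$ and $K$ have the same square, $(K^{(i)}-K)^2=-2K\cdot(K^{(i)}-K)$. Hence
\[
\sum a_i(K^{(i)}-K)^2=4K^2<0.
\]
So $\Pi$ has an edge whose endpoints $K_1,K_2$ satisfy $(K_1-K_2)^2<0$. Write $K_1-K_2=2C$, and let $r\geq 1$ be the divisibility of the integral class $C$. Then $C^2$ is a negative multiple of $r^2$, and $C^2\ne-1$ by hypothesis. It follows that $C^2+r<0$.

By unimodularity, there is a class $D$ with $C\cdot D=-r$. For the data $K_1,K_2,D$ we have $q=0$ and $n=r\ge1$. Suppose that $K_1+2A$ and $K_2-2A$ are both basic, with $A\ne0$. Their midpoint lies on our edge, so both of them lie on it. The square is a nonconstant quadratic function along the edge, so it takes the value $c_1^2(X)$ only at the two endpoints. Hence $A=-C$, and
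\[
A^2+A\cdot D=C^2+r<0.
\]
Thus \eqref{hyp} holds. Proposition~\ref{relation} gives $SW(K_1)SW(K_2)=0$, a contradiction.
\end{proof}

For example, no smooth structure on $3\CP\#k\CPb$ with $k\ge20$ can be shown to be minimal by the test used in \cite{AP}, whatever surgeries are used to construct it. On a spin manifold there are no classes of square $-1$, so the test is passed automatically.

\begin{cor} Let $X$ be a closed, simply connected, smooth spin $4$-manifold with $b_2^+>1$ and nontrivial Seiberg--Witten invariant. Then $2e(X)+3\sigma(X)\ge0$. In other words, if its intersection form is $2m(-E_8)\oplus lH$, then $l\ge4m-1$.
\end{cor}

This is the inequality of the $\frac32$-conjecture \cite{GS} for such manifolds of negative signature. It is sharp for the elliptic surfaces $E(2m)$.

\begin{rmk} Theorem~\ref{theorem1} removes the simple type hypothesis from known results whenever $b_1=0$. For instance, the inequality $|K\cdot\Sigma|+\Sigma^2\le2g-2$ of Ozsv\'ath and Szab\'o \cite{OS}, for basic classes $K$ and embedded surfaces $\Sigma$ of genus $g>0$ and negative square, now holds on every $X$ with $b_1=0$ and $b_2^+>1$. We have not treated manifolds with $b_1>0$, where Lemma~\ref{erase} would require the vanishing of the invariants with insertions from $H_1$ as well. Nor do we claim that the class of square $-1$ which Theorem~\ref{theorem2} provides when $c_1^2<0$ is represented by an embedded sphere.
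\end{rmk}

\end{document}
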